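\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathsf{w}}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\lec}{\lesssim}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Blow-up and resolution for Adkins--Nappi wave maps]{Finite time blow-up and unconditional soliton resolution for a semi-linear Skyrme equation}
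\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The co-rotational Adkins--Nappi equation is an energy super-critical, semi-linear relative of the Skyrme model. Its solutions are known to be global and to scatter to a soliton provided that the critical Sobolev norm stays bounded. Lawrie and Rodriguez conjectured that this proviso is unnecessary. We settle the conjecture. The scattering half is true: every weak solution with bounded energy, of any degree, converges in the energy norm to the soliton plus a free wave. The regularity half is false: in every degree, smooth data that blow up in finite time are dense in the energy space. The construction also gives real-valued blow-up for the defocusing quintic wave equation in $\R^{1+5}$.
\end{abstract}
\maketitle

\section{Introduction}

Wave maps from $\R^{1+3}$ to $\mathbb S^3$ have two defects as a model of particles: they can become singular in finite time \cite{Shatah}, and they admit no solitons. Skyrme, and later Adkins and Nappi \cite{AN}, modified the Lagrangian in order to cure both. For Skyrme's model in the co-rotational class the cure works, and Jeong \cite{J} recently proved global well-posedness and soliton resolution. Here we determine what happens for the model of Adkins and Nappi.

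\subsection{Adkins--Nappi wave maps}
Set $k(\psi)=\psi-\sin\psi\cos\psi$. The azimuth angle of a co-rotational Adkins--Nappi map solves
\begin{equation}\label{an}
\psi_{tt}-\psi_{rr}-\frac2r\psi_r+\frac{\sin2\psi}{r^2}+\frac{k(\psi)k'(\psi)}{r^4}=0 ,
\end{equation}
and the energy of $\vec\psi=(\psi,\psi_t)$ is
\[
\E(\vec\psi)=\frac12\int_0^\infty\Big(\psi_t^2+\psi_r^2+\frac{2\sin^2\psi}{r^2}+\frac{k(\psi)^2}{r^4}\Big)r^2\,dr .
\]
For $n\in\Z$ let $\E_n$ be the set of finite energy data with $\psi(0)=0$ and $\psi(\infty)=n\pi$. By \cite{L} and \cite[Theorem 2.1]{LR}, $\E_n$ contains exactly one stationary solution $\vec Q_n=(Q_n,0)$. It satisfies $Q_n=O(r)$ and $Q_n'=O(1)$ at the origin, and $Q_n-n\pi=O(r^{-2})$ at infinity. The linearization of \eqref{an} at the vacuum is
\begin{equation}\label{lin}
\varphi_{tt}-\varphi_{rr}-\frac2r\varphi_r+\frac2{r^2}\varphi=0 .
\end{equation}

The equation is energy super-critical, and its Cauchy theory is set in $\HH=(\dot H^2\times\dot H^1)\cap(\dot H^1\times L^2)(\R^3)$; see \cite{GNR} for small data. Lawrie \cite{L} proved for $n=0$, and Lawrie and Rodriguez \cite{LR} for all $n$, that a solution satisfying
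\begin{equation}\label{hyp}
\sup_{0\le t<T_+}\|\vec\psi(t)-\vec Q_n\|_{\HH}<\infty
\end{equation}
is global and scatters to $\vec Q_n$ in $\HH$. Conjecture 1 of \cite{LR} asserts that for smooth compactly supported data, and without \eqref{hyp},
\begin{itemize}
\item[(i)] the solution is global, and
\item[(ii)] it equals $\vec Q_n$ plus a solution of \eqref{lin} plus an error that tends to zero in $\dot H^1\times L^2$.
\end{itemize}
Both parts appear to have remained open. We prove (ii) in a stronger form and disprove (i).

A \emph{weak solution of degree $n$} is a distributional solution of \eqref{an} on $\{t>0,\,r>0\}$ such that $\vec\psi\in C([0,\infty);H^1_{\rm loc}\times L^2_{\rm loc}(0,\infty))$, $\vec\psi(t)\in\E_n$ for all $t$, and $\sup_t\E(\vec\psi(t))<\infty$. No energy inequality is required.

\begin{thm}\label{res}
Let $n\in\Z$. Every element of $\E_n$ is the initial value of a weak solution. For every weak solution $\psi$ of degree $n$ there is a finite energy solution $\varphi_L$ of \eqref{lin} such that
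\[
\|\vec\psi(t)-\vec Q_n-\vec\varphi_L(t)\|_{\dot H^1\times L^2(\R^3)}\to0\quad\text{as }t\to\infty .
\]
In particular, this holds for every global solution in $\vec Q_n+\HH$.
\end{thm}

We call data \emph{smooth} if $\psi_0/r$ and $\psi_1/r$ are smooth radial functions.

\begin{thm}\label{blow}
There is $\be\in(1,1.03)$ with the following property. For each $n\in\Z$, the smooth data in $\E_n$ that equal $(n\pi,0)$ for large $r$ and whose solutions satisfy $T_+<\infty$,
\begin{gather*}
\liminf_{t\to T_+}(T_+-t)^{\be/2}\psi_r(t,0)<0<\limsup_{t\to T_+}(T_+-t)^{\be/2}\psi_r(t,0),\\
\|\vec\psi(t)-\vec Q_n\|_{\HH}\gtrsim(T_+-t)^{-(\be-1)/2}\quad\text{as }t\to T_+,
\end{gather*}
are dense in $\E_n$ for the distance $\|\vec\psi-\vec\psi'\|_{\dot H^1\times L^2}+|\E(\vec\psi)-\E(\vec\psi')|$. The same is true with $(Q_n,0)$ in place of $(n\pi,0)$.
\end{thm}

The proof of Theorem \ref{blow} also applies to the equation that governs \eqref{an} at small scales.

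\begin{thm}\label{quintic}
There are real-valued radial data in $C_c^\infty(\R^5)$ for which the solution of $u_{tt}-\Delta u+u^5=0$ blows up in finite time.
\end{thm}

\begin{rem}
Thus \eqref{hyp} is not needed for scattering in the energy norm. It cannot be dropped from the global existence statement, even in degree zero and for arbitrarily small energy. The energy does not concentrate at our singularities, in agreement with \cite{GR}.
\end{rem}

\begin{rem}
The convergence in Theorem \ref{res} is in the topology of the conjecture, which is weaker than that of $\HH$. We do not decide whether the $\HH$ norm of a global solution can be unbounded. Nor do we address uniqueness of weak solutions or stability of the blow-up.
\end{rem}

\subsection{Earlier work and outline of the proofs}
Blow-up for a defocusing equation by way of an imploding fluid was discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Shao, Wei and Zhang \cite{SWZ1,SWZ2} carried this over to complex-valued waves, using the relativistic Euler equations, and Buckmaster and Chen \cite{BC} treated $(d,p)=(4,7)$.

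Two real-valued results are known for $u_{tt}-\Delta u+u^p=0$. Cadiot, Ionescu and Palasek \cite{CIP} found discretely self-similar solutions with computer assistance; for $p=5$ they need $d\ge7$. Closest to the present paper is the work of Shao, Wei and Zhang \cite{SWZ3}, which covers $d\ge4$ and all sufficiently large odd $p$. Their solutions are modulated periodic waves in the sense of Whitham \cite{Wh}. We use the same ansatz and, like them, correct the phase by logarithmic terms and take it as a time coordinate. They control the periodic linearized potential in analytic norms, under a quantitative condition on the Euler profile that they verify for large $p$. None of these results reaches $d=p=5$, which is the case relevant to \eqref{an}.

Section \ref{s:profile} constructs an analytic Euler profile for $d=p=5$. The phase portrait, the change of variables and the shooting between two resonances follow \cite{MRRS,SWZ1}, and polynomial barriers were used in \cite{BCG,SWZ1}. Our barrier can be checked by hand. Section \ref{s:app} builds an approximate solution whose error vanishes to infinite order.

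The main new step is in Section \ref{s:lin}. The linearized equation is a Hill equation in time, and parametric resonance makes its Cauchy problem exponentially unstable, as in \cite{Leb}. We do not solve the Cauchy problem. Viewed as an evolution in the \emph{radial} variable, the equation has only one bad spectral band, and this band is separated from the others by a gap. This yields a Carleman estimate with polynomial loss that needs no quantitative condition on the profile. The error is then removed by a source outside the light cone, found by duality as in control theory \cite{Lions,Zu}. Theorems \ref{blow} and \ref{quintic} are proved in Section \ref{s:blow}.

Theorem \ref{res} is proved in Section \ref{s:res}, which is independent of Sections \ref{s:profile}--\ref{s:blow}. Away from the origin we use a version of the channels of energy argument of \cite{DKM,KLS,L}; as in \cite{J}, no profile decomposition is needed. Near the origin we use Shen's inward and outward energies \cite{Shen} in place of a Cauchy theory.

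\section{Preliminaries}

\subsection{The $5d$ reduction}
Data in $\E_n$ satisfy
\begin{equation}\label{ptw}
|\psi|\le C(\E),\qquad |\psi-n\pi|\le C(\E)\,r^{-1/2}.
\end{equation}
The first bound is \cite[Lemma 2.1]{L}, and the second follows from Cauchy--Schwarz. With $\psi=ru$ and $\Box=\p_t^2-\p_r^2-\frac4r\p_r$, equation \eqref{an} becomes
\begin{equation}\label{ueq}
\Box u+F(r,u)=0,\qquad F=\tfrac43u^5+u^3F_1(r^2u^2)+r^2u^7F_2(r^2u^2),
\end{equation}
where $F_1,F_2$ are entire. A smooth solution continues as long as $u$ is bounded. We write
\[
df\cdot dg=f_tg_t-f_rg_r,\qquad \dv(\mu\nabla f)=\mu\Box f+d\mu\cdot df .
\]

\subsection{A Hill operator}
Let $P$ solve $P''+\frac43P^5=0$ with $P(0)=0$, $P'(0)=1$, and let $T$ be its first positive zero. Then $P(\te+T)=-P(\te)$. Set
\[
V_0=\tfrac{20}3P^4,\qquad \A=-\p_\te^2-V_0,\qquad \Pi=\mathbf 1_{(-\infty,0)}(\A)\quad\text{on }L^2(\R).
\]
On the cell $I_j=[jT,(j+1)T]$ define $q_j(y,z)=\int_{I_j}(y'z'-V_0yz)\,d\te$. Let $\tilde y=y-k_jP'$ be the part of $y$ orthogonal to $P'$ in $L^2(I_j)$, and put $|y|_j=\|\tilde y\|_{H^1(I_j)}$.

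\begin{lem}\label{hill}
There are $c_0,C>0$ such that the following hold.
\begin{itemize}
\item[(a)] Every smooth $2T$-periodic function is of the form $\A p+\mathrm{const}\cdot P'$, with $p$ smooth and $2T$-periodic.
\item[(b)] $q_j(P',z)=0$ for all $z\in H^1(I_j)$. Hence $|q_j(y,z)|\le C|y|_j|z|_j$.
\item[(c)] $\ang{\A y,\Pi y}\le-c_0\|\Pi y\|^2$ and $\|\Pi y\|_{H^1}\le C\|\Pi y\|$. The kernel of $\Pi$ is $O(e^{-c_0|\te-\te'|})$.
\item[(d)] $c_0\sum_j|y|_j^2\le\ang{\A y,y}+C\|\Pi y\|^2$ for $y\in H^1(\R)$.
\end{itemize}
\end{lem}

\begin{proof}
The solutions of $\A y=0$ are spanned by $P'$ and the unbounded function $P+2\te P'$. The Fredholm alternative gives (a). Since $P''=0$ at the ends of $I_j$, an integration by parts gives (b).

For the rest we use standard Floquet theory \cite{Ea}. Let $E_1(\xi)\le E_2(\xi)\le\cdots$ be the eigenvalues of $\A$ on functions with $y(\te+T)=e^{i\xi}y(\te)$, $\xi\in[0,2\pi]$. The function $P'$ is antiperiodic with one zero in $[0,T)$, so $0$ is $E_1(\pi)$ or $E_2(\pi)$. The function $P$ is also antiperiodic, and $\int_0^TP\A P=-\frac{16}3\int_0^TP^6<0$. Therefore $E_1(\pi)<0=E_2(\pi)$, and the first gap is open. It follows that
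\[
E_1(\xi)\le-c_0,\qquad E_2(\xi)\gtrsim(\xi-\pi)^2,\qquad E_3(\xi)\ge c_0 .
\]
Thus $\Pi$ is the Riesz projection on the first band. This gives (c), because the Green's function decays exponentially off the spectrum.

By analytic perturbation theory, the normalized eigenfunction $e_2$ of $E_2(\xi)$ satisfies $|e_2|_0\lec|\xi-\pi|$. On its orthogonal complement, $|\A|$ controls the $H^1(I_0)$ norm. Hence $|y|_0^2\lec\ang{|\A|y,y}$ in each fiber, uniformly in $\xi$. Integrate in $\xi$ and use $|\A|\le\A+C\Pi$ to obtain (d).
\end{proof}

\section{The imploding profile}\label{s:profile}

Inserting $u=\mu^{1/2}P(\phi)$ into $\Box u+\frac43u^5=0$ leads, at top order, to
\begin{equation}\label{euler}
\mu^2=d\phi\cdot d\phi,\qquad \dv(\mu\nabla\phi)=0 .
\end{equation}
Put $\tau=-t>0$ and $Z=r/\tau$. For solutions with $\mu$ homogeneous of degree $-\be$, the function $v(Z)=\phi_r/\phi_t$ solves
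\begin{equation}\label{ode}
ZAv'=(1-v^2)\big[2\be(1-v^2)Z-4v(1-Zv)\big],\qquad A=(1-Zv)^2-2(Z-v)^2 .
\end{equation}

\begin{prop}\label{profile}
There are $\be\in(1,1.03)$, $0<Z_s<1<Z_1$ and an odd real analytic solution $v:[-Z_1,Z_1]\to(-1,1)$ of \eqref{ode} with the following properties: $v'(0)=2\be/5$; $v<Z$ and $Zv<1$ on $(0,Z_1]$; $v>0$ on $(0,Z_s]$; and the only zero of $A$ on $[0,Z_1]$ is a simple zero at $Z_s$.
\end{prop}

The proof takes four steps. The notation introduced in them is local to this section.

\subsection{Step 1: the phase portrait}
Put $w=(Z-v)/(1-Zv)$, $a=\be/(2-\be)$ and $g=(4-2\be)(aw-v)$. Then $A=(1-Zv)^2(1-2w^2)$. For $Z<1$, solutions of \eqref{ode} are orbits of
\begin{equation}\label{vw}
\dot v=(1-v^2)g,\qquad \dot w=(v+w)(1-2w^2)-(1-w^2)g,
\end{equation}
and along these orbits $(\operatorname{artanh}Z)^{\cdot}=(v+w)(1-2w^2)/(1-w^2)$. We determine $\be$ from a parameter $s\in[4,21/5]$ by
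\[
e=\frac{s(s-3)}{s+1},\qquad a^2=\frac2{1+e},
\]
so that $1<\be<1.03$. We also set $\lambda=2(s-1)(s-3)/(s+1)$ and $R=2s/(s-3)\in[7,8]$.

The origin is a saddle of \eqref{vw}. Its unstable manifold is an odd analytic graph $v(Z)$ with $v'(0)=2\be/5$, and one branch $\Gamma$ enters the triangle $\{0<v<aw,\ w<1/\sqrt2\}$. The field points inward on the sides of the triangle, and $v$ and $Z$ increase inside it. So $\Gamma$ converges to the \emph{sonic point} $(a/\sqrt2,1/\sqrt2)$. Let $Z_s<1$ be the value of $Z$ there.

On $\{v+w>0\}$ we use the coordinates
\[
x=1-\frac{2v}{\be(v+w)},\qquad W=\frac{4(1-v^2)}{\be^2(v+w)^2}-e .
\]
Substitution turns \eqref{vw} into $(\dot x,\dot W)=-\frac14\be^2(v+w)^2(\D,\NN)$, where
\[
\D=(4e+6)x-13x^2+7x^3-(1-5x)W,\qquad \NN=2(e+W)(W-2x+3x^2).
\]
The sign of $x$ is that of $aw-v$, and
\begin{equation}\label{sonic}
2w^2>1\iff W<(8/\be-2)x+x^2 .
\end{equation}
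The sonic point is $(x,W)=(0,0)$. There the field $(\D,\NN)$ has the eigenvalue $\lambda$, with eigenvector $(1,2s)$, and the eigenvalue $R\lambda$, with an eigenvector of negative slope. On $\Gamma$ we have $x>0$ and, by \eqref{sonic}, $W>0$. So $\Gamma$ arrives with slope $2s$.

\subsection{Step 2: Taylor coefficients and a barrier}
Let $\RR[W]=\D W'-\NN$ and $\s=1/s\in[\frac5{21},\frac14]$. For $W=\sum_{j\ge1}\om_j(sx)^j$ with $\om_1=2$, the series $\RR[W]$ starts at $x^2$. Its coefficient of $x^j$ is $s^{j+1}(N_j-d_j\om_j)$, where
\[
d_j=\s\lambda(R-j)=2\,\frac{1-\s}{1+\s}\,(3j\s-j+2),
\]
$N_2=d_2$, and for $j\ge3$
\begin{align*}
N_j={}&-\frac{j+1}2\sum_{\substack{i+l=j+1\\ i,l\ge2}}\om_i\om_l+\frac{5j-4}2\,\s\sum_{i+l=j}\om_i\om_l\\
&-(13j-17)\s^2\om_{j-1}+(7j-20)\s^3\om_{j-2}.
\end{align*}
Define $\om_j=N_j/d_j$ for $2\le j\le6$, and also for $j=7$ when $R>7$. Then $\om_2=1$. With $a_j=-(j+1)+2(5j-4)\s-(13j-17)\s^2$ we find
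\begin{align*}
N_3&=2(1-\s)(10\s-1-\s^2),\qquad N_4=a_4\om_3+8\s+8\s^3,\\
N_5&=a_5\om_4+(21\s+15\s^3-3\om_3)\om_3,\\
N_6&=a_6\om_5-(7\om_3-26\s-22\s^3)\om_4+13\s\om_3^2,\\
N_7&=a_7\om_6-(8\om_3-31\s-29\s^3)\om_5-(4\om_4-31\s\om_3)\om_4,\\
N_8&=a_8\om_7-(9\om_3-36\s-36\s^3)\om_6-(9\om_4-36\s\om_3)\om_5+18\s\om_4^2 .
\end{align*}

\begin{lem}\label{table}
For $7\le R\le8$ we have $1.43<\om_3<1.44$, $2.7<\om_4<2.8$, $6.3<\om_5<7$, $18<\om_6<30$ and $N_7>5d_7\om_6\ge0$.
\end{lem}

\begin{proof}
We prove the bounds in order. On the stated ranges, each of $N_4$, $N_5$, $N_6$, $N_7-5d_7\om_6$ increases in its last variable $\om_i$ and decreases in the earlier ones. So it suffices to show that the nine functions $f(\s)$ in the table are positive. In each of them the $\om_i$ are replaced by the constants shown. The two middle columns give lower bounds for the endpoint values.
\[
\begin{array}{l|l|l|l|r}
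f&(\om_3,\om_4,\dots)&f(5/21)&f(1/4)&|f''|\le\\ \hline
N_3-1.43d_3&&0.0064&0.011&150\\
1.44d_3-N_3&&0.0075&0.0037&150\\
N_4-2.7d_4&(1.43)&0.072&0.046&1000\\
2.8d_4-N_4&(1.44)&0.026&0.064&1000\\
N_5-6.3d_5&(1.44,\,2.7)&0.29&0.056&1000\\
7d_5-N_5&(1.43,\,2.8)&0.037&0.39&1000\\
N_6-18d_6&(1.44,\,2.8,\,6.3)&2.14&0.65&14000\\
30d_6-N_6&(1.43,\,2.7,\,7)&0.27&4.59&14000\\
N_7-90d_7&(1.44,\,2.8,\,7,\,18)&18.3&1.41&14000
\end{array}
\]
The last column uses $|d_j''|=16(2j-1)(1+\s)^{-3}\le8.5(2j-1)$. The interval has length $1/84$, so $f$ differs from its chord by at most $\max|f''|/56448$. In the three groups of rows this is less than $0.003$, $0.018$ and $0.25$ respectively.
\end{proof}

Write $B_j=\sum_{i\le j}\om_i(sx)^i$.

\begin{lem}\label{barrier}
For $7<R\le8$ we have $N_8>0$, and $\RR[B_7](x)>0$ for all $x<0$.
\end{lem}

\begin{proof}
The formula for $N_j$, with $\om_i=0$ for $i\ge8$, gives
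\[
\RR[B_7](-\s y)=sy^8\,(c_0+c_1y-c_2y^2+c_3y^3-c_4y^4+c_5y^5+c_6y^6).
\]
By Lemma \ref{table}, $\om_7>5\om_6>90$. Using also $a_8\ge3.21$, we obtain
\begin{align*}
c_0&=N_8\ge3.21\om_7-3.91\om_6-60\ge1.7\om_7,\\
c_1&=(10\om_3-41\s-43\s^3)\om_7+(10\om_4-41\s\om_3)\om_6+(5\om_5-41\s\om_4)\om_5\ge3.3\om_7,\\
c_2&=(11\om_4-46\s\om_3)\om_7+(11\om_5-46\s\om_4)\om_6-23\s\om_5^2\le25\om_7,\\
c_3&=(12\om_5-51\s\om_4)\om_7+(6\om_6-51\s\om_5)\om_6\ge39\om_7,\\
c_4&=(13\om_6-56\s\om_5)\om_7-28\s\om_6^2\le13\om_6\om_7,\\
c_5&=(7\om_7-61\s\om_6)\om_7\ge19\om_6\om_7,\qquad c_6=33\s\om_7^2\ge39\om_6\om_7 .
\end{align*}
For $y>0$ one has $25y^2-39y^3\le1.53$ and $y^3(13-19y-39y^2)\le0.11$. Since $\om_6<30$, the bracket is at least $\om_7(1.7-1.53+3.3y-30\cdot0.11y)>0$.
\end{proof}

\subsection{Step 3: shooting}
The substitution $W=x(2s+p)$ turns $\RR[W]=0$ into $xp'=(R-1)p+O(|x|+p^2)$, with an analytic right side. For $7<R<8$ the Briot--Bouquet theorem gives an analytic solution
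\[
W_a=B_7+\om_8(sx)^8+\cdots,\qquad \om_8=N_8/d_8<0 .
\]
Near the sonic point $\Gamma$ is a graph $W=S(x)$, $x>0$, with $p\to0$. The equation for $p$ shows that $p=O(x)$. It also shows that $\{|p|\le Kx,\ x\le x_0\}$ is invariant as $x$ decreases, if $K$ is large and $x_0$ is small. Since $\Gamma$ depends continuously on $R$, it follows that $S=2sx+O(x^2)$ locally uniformly in $R\in[7,8]$.

For $j=7,8$ put $n_j=s^{j+1}N_j/\lambda>0$. The difference $\Delta=S-B_{j-1}$ satisfies $x\Delta'=(R+O(x))\Delta-(n_j+O(x))x^j$. Hence
\begin{equation}\label{shoot}
S-B_{j-1}=x^R(1+O(x))\Big[O(1)+\int_x^{x_0}(n_j+O(y))\,y^{j-1-R}\,dy\Big].
\end{equation}
Here the bounds are locally uniform for $R\in[7,8]$ if $j=7$, and for $R\in(7,8]$ if $j=8$, and the term $O(1)$ does not depend on $x$.

The case $j=8$ shows that $C(R)=\lim_{x\to0}x^{-R}(S-B_7)$ exists, is continuous on $(7,8)$, and tends to $+\infty$ as $R\to8$. In the case $j=7$, evaluate the integral and note that $n_7/(R-7)=s^7\om_7$. This gives
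\[
C(R)=-\frac{n_7}{R-7}\,x_0^{7-R}+O(1)\to-\infty\quad\text{as }R\to7 .
\]
We fix $R\in(7,8)$ with $C(R)=0$. The difference $S-W_a$ solves $x\Delta'=(R+O(x))\Delta$ and is $o(x^R)$, so it vanishes.

Since $2s>8/\be-2$, \eqref{sonic} shows that $1-2w^2$ has a simple zero at $x=0$ along $W_a$. So has $\dot x$. Therefore $dZ/dx\neq0$ there, $v(Z)$ continues analytically through $Z_s$, and $A$ has a simple zero at $Z_s$.

\subsection{Step 4: reaching the light cone}
Follow the branch $x<0$ of $W_a$ along the field $(\D,\NN)$, which is the reversal of \eqref{vw}. It starts in $\{w>1/\sqrt2\}$, and below $B_7$ because $\om_8<0$.

Let $x_1<0$ be the first point to the left of $0$ at which $B_7=-e$. There $B_7'\ge0$ and $\NN=0$, so Lemma \ref{barrier} forces $\D(x_1,-e)>0$. Now $\D(x,-e)=(1-x)(e+6x-7x^2)$. Hence $x_1>-1/6$, and $\D(x,-e)>0$ on $[x_1,0]$. On the other nullcline $W=2x-3x^2$ we have $\D=4x(e+1-2x^2)$. So the only equilibrium in the closure of
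\[
\{x_1<x<0,\ -e<W<B_7(x)\}
\]
is the source $(0,0)$. The line $W=-e$ is invariant, and by Lemma \ref{barrier} the orbit cannot cross the graph of $B_7$. By the Poincar\'e--Bendixson theorem it leaves the region through $x=0$, with $-e<W<0$.

Up to that time $0<v<1$ and $v\ge aw$. The set $\{v>aw,\ |w|\le1/\sqrt2,\ v<1\}$ is invariant under the reversed flow, so the orbit cannot have entered it. Thus $1/\sqrt2<w<1$ throughout, and $Z$ increases.

We have reached a point with $Z<1$, $v=aw\in(0,1)$ and $A<0$. From there on, \eqref{ode} shows that $v$ decreases while $w$ and $aw-v$ increase. So $A$ stays away from zero and $|v'|\lec1-v^2$. The solution therefore extends to $Z=1$ with $|v|<1$, and hence a little further. This proves Proposition \ref{profile}. \qed

\section{The approximate solution}\label{s:app}

Put $\al=\be-1$. Define an even function $M>0$ by $M(0)=1$ and $(1-Zv)M'/M=\be v+(Z-v)v'/(1-v^2)$, and set
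\[
\mu_0=\tau^{-\be}M(Z),\qquad \phi_0=\frac{\tau\mu_0(1-Zv)}{\al\sqrt{1-v^2}}\simeq\tau^{-\al}.
\]
The equation for $M$ says that $\mu_0(1-v^2)^{-1/2}(dt+v\,dr)$ is closed. By homogeneity this form equals $d\phi_0$. Equation \eqref{ode} then says that $(\mu_0,\phi_0)$ solves \eqref{euler}. The linearization of \eqref{euler} at $\phi_0$ is
\[
\mathcal W\dot\phi=\dv\big(\mu_0\nabla\dot\phi+\mu_0^{-1}(d\phi_0\cdot d\dot\phi)\nabla\phi_0\big).
\]
In this section $f$ and $f_i$ denote even analytic functions on $[-Z_1,Z_1]$.

\begin{lem}\label{corr}
For every $z_0\in\R$, integer $j\ge0$ and $f$, the equation $\mathcal W\dot\phi=\tau^{-z_0-2-\be}(\log\tau)^jf(Z)$ has a solution that is a finite sum $\tau^{-z_0}\sum_i(\log\tau)^if_i(Z)$.
\end{lem}

\begin{proof}
For $z\in\mathbb C$ one computes
\[
\frac{(1-v^2)\tau^{z+2}}{\mu_0}\,\mathcal W(\tau^{-z}y)=-Ay''+\Big(2zB+b_0-\frac4Z\Big)y'+\big((2-v^2)z^2+b_1z\big)y .
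\]
Here $B=Z(1-v^2)+Z-v$ is positive for $Z>0$, and $b_0$ (odd) and $b_1$ (even) are analytic and independent of $z$. The only singular points are $0$ and $Z_s$, and both are regular singular. The exponents at $0$ are $0$ and $-3$. The exponents at $Z_s$ are $0$ and a non-constant affine function of $z$. So near each of the two points the Frobenius method gives an analytic particular solution, and an analytic homogeneous solution with value $1$. These depend meromorphically on $z$, and they are even at $0$.

The two homogeneous solutions are independent for generic large real $z$. Indeed, for large $z$ the one that is regular at $0$ has $y,y'>0$ on $(0,Z_s)$, because $y''>0$ at a first zero of $y'$. If it were analytic at $Z_s$, the equation at that point would say that a positive number is zero.

Matching at an intermediate point, we get even analytic functions $y_z$ on $[-Z_1,Z_1]$, meromorphic in $z$, with $\mathcal W(\tau^{-z}y_z)=\tau^{-z-2-\be}f$. Take for $\dot\phi$ the residue at $z_0$ of $(-1)^jj!\,(z-z_0)^{-j-1}\tau^{-z}y_z$.
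\end{proof}

We write $\OO(\tau^b)$ for a smooth function of $\tau$, $Z$ and possibly $\te$, even in $Z$, all of whose derivatives with respect to $\tau\p_\tau$, $\p_Z$ and $\p_\te$ are $O(\tau^b)$.

\begin{prop}\label{app}
For small $\tau$ and $Z\le Z_1$ there are $\phi=\phi_0(1+\OO(\tau^{3\al/2}))$ and $\Upsilon(\te,t,r)=\OO(\tau^{2\al})$, periodic in $\te$, with the following properties. With $\mu=(d\phi\cdot d\phi)^{1/2}$,
\[
\mathcal M:=\mu^{-3}\dv(\mu\nabla\phi)=\OO(\tau^{5\al/2}),
\]
and $u_a=\mu^{1/2}\big(P(\phi)+\Upsilon(\phi,t,r)\big)$ satisfies $\Box u_a+F(r,u_a)=\OO(\tau^b)$ for every $b$.
\end{prop}

\begin{proof}
Put $g=P+\Upsilon$ and $\tilde F=F-\frac43u^5$. Then $\mu^{-5/2}(\Box u_a+F(r,u_a))$ is the value at $\te=\phi$ of
\begin{equation}\label{resid}
g_{\te\te}+\tfrac43g^5+\mathcal Mg_\te+2\mu^{-2}d\phi\cdot dg_\te+\mu^{-5/2}\Box(\mu^{1/2}g)+\mu^{-5/2}\tilde F(r,\mu^{1/2}g).
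\end{equation}
We first work with formal sums of terms $\tau^b(\log\tau)^jf(Z)p(\te)$, where $p$ is smooth and $2T$-periodic, and only finitely many terms have $b$ below any given bound. The \emph{order} of such a sum is its least exponent $b$. The operator $\mu^{-2}d\phi\cdot d$ raises the order by $\al$, and $\mu^{-5/2}\Box\mu^{1/2}$ raises it by $2\al$. By \eqref{ueq}, the last term of \eqref{resid} has order at least $2-\be>3\al$.

For $(\phi,\Upsilon)=(\phi_0,0)$ the only term of order less than $3\al$ is $\mu_0^{-5/2}(\Box\mu_0^{1/2})P$. Since $P$ is orthogonal to $P'$, Lemma \ref{hill}(a) removes it by a choice $\Upsilon=\tau^{2\al}f(Z)p(\te)$.

Suppose now that \eqref{resid} has order at least $b\ge3\al$. By Lemma \ref{hill}(a), its terms of order less than $b+\al$ can be written as $\A\dot\Upsilon+\dot mP'$, with $\dot m$ independent of $\te$. Solve $\mu_0^{-3}\mathcal W\dot\phi=-\dot m$ by Lemma \ref{corr}. Then $\dot\phi/\phi_0$ has order at least $b-\al\ge2\al$.

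Replace $(\phi,\Upsilon)$ by $(\phi+\dot\phi,\Upsilon+\dot\Upsilon)$. Modulo terms of order at least $b+\al$, the first two terms of \eqref{resid} change by $-\A\dot\Upsilon$, and the third changes by $-\dot mP'$. The last three do not change, by the order count above and because $dg_\te=d\Upsilon_\te$. So the new residual has order at least $b+\al$.

Iteration gives a formal solution. In it $\phi/\phi_0-1$ has order at least $2\al$, $\mathcal M$ has order at least $3\al$, and the leading term of $\Upsilon$ has no logarithm. Borel's lemma provides functions $\phi$ and $\Upsilon$ with these expansions. Then \eqref{resid} is $\OO(\tau^b)$ for all $b$. After setting $\te=\phi$, each derivative costs only a fixed power of $\tau$.
\end{proof}

Fix $1<Z_2<Z_3<Z_1$. We cut $u_a$ off smoothly between $Z=Z_3$ and $Z=Z_1$ and regard it as a radial function on $\R^5$. Put
\[
V=F_u(r,u_a),\qquad L=\Box+V .
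\]
Every derivative of $V$ is bounded by a power of $\tau^{-1}$. For $Z\le Z_3$,
\begin{equation}\label{V}
V=\mu^2\big(V_0(\phi)+O(\tau^{2\al})\big).
\end{equation}

\section{The linearized equation}\label{s:lin}

\subsection{Comoving coordinates}
Define
\[
\te=\phi,\qquad \rho=\Big(\frac{\tau r^4\mu_0^2(Z-v)}{\sqrt{1-v^2}}\Big)^{1/5},\qquad \ell(\te)=\te^{-(1-2\be/5)/\al}.
\]
Then $\rho$ is $\tau^{1-2\be/5}Z$ times a positive even analytic function of $Z$. By \eqref{euler} and homogeneity, $d\rho$ is a positive multiple of $dr+v\,dt$. In particular $d\phi_0\cdot d\rho=0$.

If $\phi$ is replaced by $\phi_0$, then $\rho/\ell$ is an odd function of $Z$ alone, with nonzero derivative. Hence for small $\tau$ the map $(\log\tau,Z)\mapsto(\log\te,\rho/\ell)$ is a diffeomorphism, and it and its inverse have bounded derivatives. We can therefore fix $X_*$ such that, for large $\te_0$, the region
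\[
\Omega=\{\te>\te_0,\ 0\le\rho<X_*\ell(\te)\}
\]
lies in $\{Z<Z_3\}$ and contains $\{Z\le Z_2,\ \tau<\tau_0\}$ for some $\tau_0=\tau_0(\te_0)\in(0,1)$.

Put $c^2=-\mu^{-2}d\rho\cdot d\rho$ and $\gamma=-2\mu^{-2}d\phi\cdot d\rho$. Since $\mu\tau\simeq\te\simeq\tau^{-\al}$, Proposition \ref{app} gives $\gamma=\rho\,\OO(\tau^{5\al/2})$. On $\Omega$ we thus have
\begin{equation}\label{coef}
c\simeq\ell/\te,\qquad |c_\te|\lec c/\te,\qquad |c_\rho|\lec1/\te,\qquad |\gamma|+\te|\gamma_\te|\lec c/\te .
\end{equation}
For $f=\mu^{1/2}g$, the chain rule and \eqref{V} give
\[
\mu^{-5/2}Lf=-\A g-\gamma g_{\te\rho}-c^2g_{\rho\rho}+\mathcal Mg_\te+\mu^{-3}\dv(\mu\nabla\rho)\,g_\rho+O(\te^{-2})g .
\]
Because $\rho$ is odd in $Z$, we have $\mu^{-3}\dv(\mu\nabla\rho)=-4c^2/\rho+\rho\,O(\te^{-2})$. Setting $g=\rho^{-3}Y$ we arrive at
\begin{equation}\label{conj}
\begin{gathered}
-\mu^{-5/2}\rho^3Lf=\PP Y+O(\te^{-2})\big(|Y|+|Y_\te|+\rho|Y_\rho|\big),\\
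\PP=\A+c^2\Big(\p_\rho^2-\frac2\rho\p_\rho\Big)+\gamma\,\p_\te\p_\rho .
\end{gathered}
\end{equation}

\subsection{The Carleman estimate}
Let $N_0\ge4$. We call a smooth function $\varpi:(0,1]\to(0,1]$ \emph{admissible} if $N(x)=x\varpi'(x)/\varpi(x)$ tends to $\infty$ as $x\to0$ and satisfies
\[
N_0\le N\le N_0+\log(1+|\log x|),\qquad |x\p_xN|+|(x\p_x)^2N|\le1 .
\]
We put $\W(\tau)=\varpi(\tau^{1-2\be/5})$. This weight vanishes to infinite order at $\tau=0$. A \emph{test function} is a radial element of $C_c^\infty(\{0<\tau<\tau_0\}\times\R^5)$.

\begin{prop}\label{carl}
If $N_0$ and then $\te_0$ are large enough, the following holds. For every admissible $\varpi$ there is $C$ such that all test functions $f$ supported in $\{Z\le Z_2\}$ satisfy
\[
\|\W f\|_{L^2_{t,x}}\le C\|\tau^{-C}\W Lf\|_{L^2_{t,x}} .
\]
\end{prop}

\begin{proof}
Let $Y=\mu^{-1/2}\rho^3f$, extended by zero outside $\Omega$. Note that $Y=O(\rho^3)$ at the axis. In this proof $\|\cdot\|$ and $\ang{\cdot,\cdot}$ refer to $L^2(d\te\,d\rho)$, and $\A$ and $\Pi$ act in $\te$. For $\kappa\in(0,1)$ define
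\[
\hat\rho=\rho+\kappa\ell(\te),\quad b=\varpi(\hat\rho)^2,\quad m=\sqrt{b_\rho},\quad \de=\frac{N(\hat\rho)\,\ell}{\te\hat\rho},\quad X=mY .
\]
Let $\e=\kappa+N_0^{-1}+\sup\de$, the supremum being over the cells that meet $\Omega$. Since $\de\le N/(\kappa\te)$, we can make $\e$ as small as we wish by choosing $\kappa$, then $N_0$, then $\te_0$. Until the last paragraph, implicit constants do not depend on these three numbers or on $\varpi$. From the definitions and \eqref{coef},
\begin{equation}\label{wts}
\begin{gathered}
\te^{-1}\lec\de/N_0,\qquad b\simeq m^2c/\de,\qquad |b_\te|\lec\kappa cm^2,\\
|m_\te|+|m_{\te\te}|\lec\kappa\de m,\qquad c|m_\rho|\lec\de m,\qquad c^2|m_{\rho\rho}|\lec\de^2m .
\end{gathered}
\end{equation}
The functions $m$, $\de$ and $\ell/\te$ vary by bounded factors on each cell $I_j$. We will estimate
\[
\|Y\|_*^2=\|mcY_\rho\|^2+\int\sum_j|X|_j^2\,d\rho .
\]
We have $\p_\rho(m^2N/\hat\rho)\ge m^2N^2/\hat\rho^2$. An integration by parts in $\rho$ therefore gives $\|\de X\|\lec\|mcY_\rho\|$. Combine this with $\|X\|_{H^1(I_j)}\lec|X|_j+\|X\|_{L^2(I_j)}$, and with Hardy's inequality at fixed $\te$, to get
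\begin{equation}\label{hardy}
\|\de X\|+\|\de X_\te\|+\|cX_\rho\|+\|cX/\rho\|\lec\|Y\|_* .
\end{equation}

\smallskip
\noindent\textbf{Step 1: the multiplier $bY_\rho$.} Integrating by parts,
\[
-\ang{\PP Y,bY_\rho}=\iint\Big(\frac{(bc^2)_\rho+(b\gamma)_\te}2+\frac{2bc^2}\rho\Big)Y_\rho^2-\int\sum_jq_j(Y,bY_\rho)\,d\rho .
\]
By \eqref{coef} and \eqref{wts}, the first integral is at least $(\frac12-C\e)\|mcY_\rho\|^2$.

On $I_j$ write $Y=\tilde Y+k_j(\rho)P'$, so that $|k_j'|\lec\|Y_\rho\|_{L^2(I_j)}$. Let $b_j$ and $m_j$ be the values of $b$ and $m$ at $\te=jT$. Two applications of Lemma \ref{hill}(b) give
\begin{align*}
q_j(Y,bY_\rho)=q_j(\tilde Y,bY_\rho)={}&\frac12\int_{I_j}b\,\p_\rho(\tilde Y_\te^2-V_0\tilde Y^2)+\int_{I_j}b_\te\tilde Y_\te Y_\rho\\
&+k_j'\int_{I_j}(b-b_j)(\tilde Y_\te P''-V_0\tilde YP').
\end{align*}
The last two terms are $O(\kappa)\,m_j|Y|_j\,\|mcY_\rho\|_{L^2(I_j)}$. In the first term we integrate by parts in $\rho$, and use
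\begin{gather*}
\int_{I_j}m^2(\tilde Y_\te^2-V_0\tilde Y^2)=q_j(m_jY,m_jY)+O(\e)|m_jY|_j^2,\\
\|X-m_jY\|_{H^1(I_j)}\lec\kappa\de\|X\|_{H^1(I_j)} .
\end{gather*}
With Lemma \ref{hill}(b) and \eqref{hardy}, this yields
\[
-\int\sum_jq_j(Y,bY_\rho)\,d\rho=\tfrac12\ang{\A X,X}+O(\e)\|Y\|_*^2 .
\]
Now apply Lemma \ref{hill}(d) and $b\simeq m^2c/\de$. For small $\e$ we obtain
\begin{equation}\label{step1}
\|Y\|_*^2\lec\|\de^{-1}m\PP Y\|^2+\|\Pi X\|^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 2: the negative band.} Commuting $m$ through $\PP$ gives
\begin{equation}\label{Xeq}
\A X+c^2\Big(X_{\rho\rho}-\frac2\rho X_\rho\Big)=m\PP Y+H_0+\p_\te H_1,
\end{equation}
where $H_1=-m\gamma Y_\rho$ and
\[
H_0=(m\gamma)_\te Y_\rho-2m_\te Y_\te-m_{\te\te}Y+c^2\Big(2m_\rho Y_\rho+m_{\rho\rho}Y-\frac2\rho m_\rho Y\Big).
\]
By \eqref{coef}, \eqref{wts} and \eqref{hardy}, $\|H_0\|+\|H_1\|\lec\e\|Y\|_*$.

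We pair \eqref{Xeq} with $\Pi X$. The second term on the left contributes
\[
J=-\ang{c^2X_\rho,\Pi(X_\rho+2X/\rho)}-\ang{(c^2)_\rho X_\rho,\Pi X}.
\]
The last bracket is $O(\e)\|Y\|_*\|\Pi X\|$. At fixed $\rho$ the region $\Omega$ is an interval, on which $|\p_\te\log c|\lec1/\te_0\lec\e$. By the kernel bound in Lemma \ref{hill}(c) and Schur's test, we may move one factor of $c$ through $\Pi$ in the first bracket, at a cost of $O(\e)\|Y\|_*^2$. Put $\hat X=cX$. Then $\|cX_\rho-\hat X_\rho\|\lec\|X/\te\|\lec\e\|Y\|_*$, and
\[
\ang{\hat X_\rho,\Pi(\hat X_\rho+2\hat X/\rho)}=\|\Pi\hat X_\rho\|^2+\|\Pi\hat X/\rho\|^2\ge0 .
\]
Hence $J\le C\e\|Y\|_*(\|Y\|_*+\|\Pi X\|)$. Since $\ang{\A X,\Pi X}\le-c_0\|\Pi X\|^2$ and $\|\p_\te\Pi X\|\lec\|\Pi X\|$, we conclude that
\begin{equation}\label{step2}
\|\Pi X\|^2\lec\|m\PP Y\|^2+\e\|Y\|_*^2 .
\end{equation}

\smallskip
\noindent\textbf{Step 3: conclusion.} By \eqref{step1} and \eqref{step2}, $\|Y\|_*\lec\|\de^{-1}m\PP Y\|$. By \eqref{wts}, \eqref{hardy} and $\rho\lec c\te$, the error term in \eqref{conj} contributes $O(N_0^{-1})\|Y\|_*$ to the right side. It can therefore be absorbed. Using \eqref{hardy} once more,
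\[
\|cm\mu^{-1/2}\rho^2f\|\lec\|\de^{-1}m\mu^{-5/2}\rho^3Lf\| .
\]

Now fix the parameters. We have $\hat\rho\simeq\tau^{1-2\be/5}$ and $N=O(\log\log\tau^{-1})$, so $\tau^C\W\lec m\lec\tau^{-C}\W$. The functions $c,\mu,\de$ are bounded above and below by powers of $\tau$. So is the density of $\rho^4d\rho\,d\te$ with respect to $r^4dr\,dt$. Since $\rho\le1$, the proposition follows.
\end{proof}

\subsection{A right inverse}
The next result solves $Lh=G$ near the closed backward light cone. It is essential that $h$ be smooth across the cone.

\begin{prop}\label{inv}
Let $\varpi$ be admissible. There are $Z_*>1$ and $C_0$ such that, with
\[
\|G\|_k=\sup_{\tau<\tau_0}\tau^{-C_0}\W(\tau)^{-1}\|G(\tau)\|_{H^k(\R^5)},
\]
the following holds. There is a linear map $G\mapsto h$, defined for radial $G$ with $\|G\|_0<\infty$, such that $Lh=G$ in $\{Z<Z_*\}$ and, for every integer $k\ge0$,
\[
\|\vec h(\tau)\|_{H^{k+1}\times H^k}\le C_k'\,\tau^{-C_k'}\,\W(\tau)\,\|G\|_k .
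\]
\end{prop}

\begin{proof}
Let $\zeta(Z)$ be a cutoff supported in $\{Z<Z_2\}$ and equal to $1$ near $[0,1]$. Let $\xi(Z)$ be a cutoff that vanishes near $[0,1]$ and equals $1$ near the support of $1-\zeta$. We claim that, for some $C_0$, all test functions satisfy
\begin{equation}\label{obs}
\|\tau^{C_0}\W f\|_{L^2H^1}\lec\|\tau^{-C_0}\W Lf\|_{L^2L^2}+\|\tau^{-C_0}\W\xi f\|_{L^2H^1}.
\end{equation}
To see this, apply Proposition \ref{carl} to $\zeta f$. The commutator $[\Box,\zeta]f$ is supported where $\xi=1$. The term $f_t$ in it is estimated by the identity
\[
\iint\eta f_t^2=\iint\big(\eta|\nabla f|^2-\eta f\Box f+\tfrac12f^2\Box\eta\big),
\]
with $\eta\ge0$ a weight supported in $\{\xi=1\}$. This bounds $\|\W f\|_{L^2L^2}$ by the right side of \eqref{obs}. Finally, $\tau^C\W$ is increasing in $\tau$. So the energy estimate for $\Box f=Lf-Vf$, started at $\tau=\tau_0$, gives \eqref{obs}.

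Put $\|G\|_{\mathcal Y}=\|\tau^{-C_0}\W^{-1}G\|_{L^2H^{-1}}$. By \eqref{obs} and the Riesz representation theorem there are radial $z$ and $y$, depending linearly on $G\in\mathcal Y$, with
\[
Lz=G+\xi y,\qquad \|\tau^{C_0}\W^{-1}z\|_{L^2L^2}+\|\tau^{C_0}\W^{-1}y\|_{L^2H^{-1}}\lec\|G\|_{\mathcal Y}.
\]

The source $\xi y$ is rough, and we now smooth it. Let $E$ be the Duhamel operator for $\Box$ with zero data at $t=0$. For all real $a$ and $k$,
\begin{equation}\label{duh}
\|(EG,\p_tEG)(\tau)\|_{H^{k+1}\times H^k}\lec\int_0^\tau\|G\|_{H^k}\lec_a\tau^{-a}\W(\tau)\,\|\tau^a\W^{-1}G\|_{L^2H^k},
\end{equation}
and the constant is uniform for $a\le0$. Let $K$ be the convolution of $\xi y$ in $x$ with a radial mollifier of radius $\tau^M$. For large $M$ it vanishes in $\{Z<Z_*\}$ for some $Z_*>1$, and
\[
\|K-\xi y\|_{H^{-2}}\lec\tau^{M-1}\|y\|_{H^{-1}},\qquad \|K\|_{H^k}\lec_k\tau^{-M(k+1)-1}\|y\|_{H^{-1}} .
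\]
The function $z'=z+E(K-\xi y)$ solves
\[
Lz'=G+K+\mathcal SG,\qquad \mathcal SG=V\,E(K-\xi y).
\]
By \eqref{duh}, $\|\mathcal SG\|_{\mathcal Y}\le C\tau_0^{M-C}\|G\|_{\mathcal Y}$, with $C$ independent of $M$. Fix $M$ so large that $\|\mathcal S\|\le\frac12$. Let $h$ and $K$ be the functions $z'$ and $K$ associated with $(1+\mathcal S)^{-1}G$. Then $Lh=G+K$, so $Lh=G$ in $\{Z<Z_*\}$.

The difference $h-E(G+K-Vh)$ is a free wave that vanishes to infinite order at $\tau=0$, in the $L^2_tL^2_x$ sense. Hence it is zero. The stated bounds follow from \eqref{duh} by induction on $k$, since $\|G\|_{\mathcal Y}\lec\|G\|_0$.
\end{proof}

\section{Proof of Theorems \ref{blow} and \ref{quintic}}\label{s:blow}

Let $\zeta$ be as above and put $G_a=\zeta\,(\Box u_a+F(r,u_a))$. By Proposition \ref{app}, every $H^k$ norm of $G_a(\tau)$ vanishes to infinite order as $\tau\to0$. By letting $N$ grow slowly enough, we can choose an admissible $\varpi$ for which the same is true of $G_a/\W$.

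Let $h(G)$ be given by Proposition \ref{inv}, and set
\[
\mathcal Q(h)=F(r,u_a+h)-F(r,u_a)-Vh .
\]
Let $\chi$ be a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2)$. For small $\tau_1$, consider the equation
\begin{equation}\label{fix}
G=-\chi(\tau/\tau_1)G_a-\zeta\,\mathcal Q(h(G)).
\end{equation}
The function $\mathcal Q$ vanishes to second order at $h=0$, and on the support of $\zeta$ its derivatives are bounded by powers of $\tau^{-1}$. The space $H^k(\R^5)$ is an algebra for $k\ge3$, and $\tau^{-C}\W$ is bounded for every $C$. It follows that, on the unit ball of $\|\cdot\|_3$,
\[
\|\zeta\mathcal Q(h(G))-\zeta\mathcal Q(h(G'))\|_3\lec(\|G\|_3+\|G'\|_3)\,\|G-G'\|_3 .
\]
Also $\|\chi(\tau/\tau_1)G_a\|_3\to0$ as $\tau_1\to0$. So \eqref{fix} has a solution for small $\tau_1$, by contraction.

If $\|G\|_k<\infty$ for some $k\ge3$, then $\|\zeta\mathcal Q(h)\|_{H^{k+1}}\lec\tau^{-C}\W^2$, and \eqref{fix} gives $\|G\|_{k+1}<\infty$. Thus all Sobolev norms of $\vec h$ vanish to infinite order at $\tau=0$. After decreasing $Z_*>1$, we have found a smooth solution $u=u_a+h$ of \eqref{ueq} on $\{0<\tau<\tau_1,\ Z<Z_*\}$, with
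\begin{equation}\label{asy}
u=\tau^{-\be/2}\big(M(Z)^{1/2}P(\phi)+o(1)\big),\qquad |\nabla_{t,x}u|\lec\tau^{-3\be/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{blow}]
By truncation and mollification, every element of $\E_n$ can be approximated, in the stated distance, by smooth data that vanish near $r=0$ and equal $(n\pi,0)$ for large $r$. The same holds with $(Q_n,0)$ in place of $(n\pi,0)$. To such data add
\[
r\,\chi_1(r/\tau_2)\,\vec u(-\tau_2,r),
\]
where $\chi_1=1$ on $[0,1]$, $\chi_1$ is supported in $[0,Z_*)$, and $\tau_2$ is small. By \eqref{asy}, the energy and the squared $\dot H^1\times L^2$ norm of this term are $O(\tau_2^{5-3\be})$, which tends to zero.

Prescribe the sum as data at $t=-\tau_2$. By finite speed of propagation the solution equals $ru$ in $\{r\le\tau\}$. In $\{r\ge\tau\}$ we have $|\psi/r|\le C/\tau$ by \eqref{ptw}. So the solution is smooth for all $t<0$.

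Since $\psi_r(t,0)=u(t,0)$ and $\phi(t,0)\to\infty$, \eqref{asy} gives the statement about $\psi_r(t,0)$. In particular the solution blows up at $t=0$. Next, $v>0$ on $[Z_s/2,Z_s]$, so at fixed $t$ the phase varies by an amount $\gtrsim\tau^{-\al}$ over this interval. Hence there is $r\simeq\tau$ with $|\psi(t,r)|\gtrsim\tau^{1-\be/2}$. Morrey's inequality gives $|\psi-Q_n|\lec r^{1/2}\|\psi-Q_n\|_{\dot H^2(\R^3)}$, and the lower bound for the $\HH$ norm follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quintic}]
The construction used only the form \eqref{ueq} of $F$, so it applies when $F_1=F_2=0$. Multiply $u$ by $(4/3)^{1/4}$ and take $\chi_1(r/\tau_2)\vec u(-\tau_2,r)$ as data. By finite speed of propagation and \eqref{asy}, the solution cannot remain smooth up to $t=0$.
\end{proof}

\section{Proof of Theorem \ref{res}}\label{s:res}

For existence, cut the data off near $r=0$ and solve \eqref{an} on $\{r>\e\}$ with $\psi(t,\e)=0$. This is a one-dimensional wave equation with a smooth nonlinearity of linear growth, so its solution is global and conserves energy. As $\e\to0$, a subsequence converges locally uniformly on $\{r>0\}$ to a distributional solution with bounded energy. The limit has degree $n$ by \eqref{ptw}, and it has the required continuity by d'Alembert's formula.

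Now let $\psi$ be any weak solution. Put $Q=Q_n$ and $z=r(\psi-Q)$. Then $(z_r,z/r,z_t)$ is bounded in $L^2(dr)$, $|z|\lec r^{1/2}$, and
\begin{equation}\label{zeq}
z_{tt}-z_{rr}+\frac2{r^2}z=\mathcal G(r,z),\qquad \mathcal G(r,0)=0 .
\end{equation}
On the range of $z$ allowed by \eqref{ptw} we have $|\p_z\mathcal G|\le K(r)$, where $K$ is locally bounded on $(0,\infty)$ and $K=O(r^{-3})$ at infinity. In particular $\mathcal G=O(r^{-5/2})$ at infinity.

\subsection{Step 1: the radiation}
Define
\[
p=z_r+\frac zr,\qquad q=z_t-\int_r^\infty z_t\,\frac{d\rho}\rho,\qquad A^\pm=q\pm p .
\]
Up to simple factors, $p$ and $q$ are the derivatives of the functions $v_0,v_1$ of \cite{KLS,L}. We have $\int p^2=\int(z_r^2+2z^2/r^2)$. The map $z_t\mapsto q$ is unitary on $L^2(0,\infty)$, being a Mellin multiplier of modulus one. Thus $(z,z_t)\mapsto(A^+,A^-)$ is an isomorphism from the energy space onto $L^2\times L^2$.

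Equation \eqref{zeq} reads $z_{tt}=p_r-p/r+\mathcal G$. It implies
\[
(\p_t\mp\p_r)A^\pm=\tilde{\mathcal G}:=\mathcal G-\int_r^\infty\mathcal G\,\frac{d\rho}\rho ,
\]
and $\tilde{\mathcal G}=O(r^{-5/2})$ at infinity. Hence $g(s)=\lim_{t\to\infty}A^-(t,t-s)$ exists for almost every $s\in\R$, and $g\in L^2(\R)$ by Fatou's lemma. Moreover,
\begin{equation}\label{char}
\begin{aligned}
A^+(t,r)&=A^+(0,t+r)+\int_0^t\tilde{\mathcal G}(t-s,r+s)\,ds,\\
A^-(t,r)&=g(t-r)-\int_0^\infty\tilde{\mathcal G}(t+s,r+s)\,ds .
\end{aligned}
\end{equation}

Let $\varphi_L$ be the solution of \eqref{lin} for which $r\varphi_L$ has $A^\pm(0,r)=g(\pm r)$. For free waves $p$ vanishes at $r=0$, so $A^\pm(t,r)=g(t\pm r)$ for all $t$. We must therefore show that $A^\pm(t)-g(t\pm\cdot)\to0$ in $L^2(0,\infty)$. By \eqref{char},
\[
\limsup_{t\to\infty}\|A^\pm(t)-g(t\pm\cdot)\|_{L^2(R,\infty)}\lec R^{-1}\qquad(R\ge1).
\]
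Also $g(t\pm\cdot)\to0$ in $L^2(0,R)$. It remains to prove that
\begin{equation}\label{goal}
p(t),\ q(t)\to0\quad\text{in }L^2(0,R)\text{ for every }R .
\end{equation}

\subsection{Step 2: rigidity}
Let $t_j\to\infty$. Along a subsequence, $z(t_j+\cdot)$ converges locally uniformly on $\R\times(0,\infty)$ to a solution $z_*$ of \eqref{zeq}. Put $\mathcal G_*=\mathcal G(r,z_*)$. The first terms on the right of \eqref{char} tend to zero locally in $L^2$. So for each $t$, $A^\pm(t_j+t)$ converges in $L^2_{\rm loc}(0,\infty)$ to
\begin{equation}\label{lim}
\pm\int_0^\infty\tilde{\mathcal G}_*(t\mp s,r+s)\,ds .
\end{equation}
Since $(rz_*)_r=rp_*$, this gives
\begin{equation}\label{key}
\sup_t|(rz_*)_r|\lec r\int_r^\infty\sup_t|\mathcal G_*|\,d\rho .
\end{equation}

We claim that $z_*=0$. From $\mathcal G_*=O(r^{-5/2})$ and \eqref{key} we get $z_*=O(r^{-1/2})$. This improves the bound on $\mathcal G_*$ to $O(r^{-7/2})$, and then $p_*=O(r^{-5/2})$. Hence $rz_*$ converges as $r\to\infty$, uniformly in $t$, to a bounded function $l(t)$. Multiply $\p_t^2z_*=\p_rp_*-p_*/r+\mathcal G_*$ by $r$, average smoothly over $r\simeq R$, and let $R\to\infty$. We find $l''=0$, so $l$ is constant.

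Fix $t_0$ and put $D(r)=\sup_t r|z_*(t+t_0,r)-z_*(t,r)|$. Then $D$ is locally bounded and tends to zero at infinity. By \eqref{lim}, the estimate \eqref{key} also holds for differences in time. Integrating it from infinity gives
\[
D(r)\lec\int_r^\infty\rho K(\rho)D(\rho)\,d\rho .
\]
Since $\rho K$ is integrable on $(r,\infty)$ for each $r>0$, Gronwall's inequality yields $D\equiv0$. Thus $Q+z_*/r$ is a stationary solution. It has finite energy by Fatou's lemma, which forces it to vanish at $r=0$, and it tends to $n\pi$ by \eqref{ptw}. By uniqueness it equals $Q$, and the claim follows.

Consequently \eqref{lim} vanishes. The sequence $t_j$ was arbitrary, so $z\to0$ locally uniformly and $p,q\to0$ in $L^2_{\rm loc}(0,\infty)$ as $t\to\infty$. In particular $q$, and hence $z_t$, tends to zero weakly in $L^2$. So $\int_r^\infty z_t\,d\rho/\rho\to0$ boundedly on compact subsets of $(0,\infty)$. Therefore
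\begin{equation}\label{loc}
z_t,\ z_r\to0\quad\text{in }L^2_{\rm loc}(0,\infty).
\end{equation}

\subsection{Step 3: no energy remains at the origin}
Put $y=r\psi$ and $U(r,y)=\sin^2\psi+k(\psi)^2/(2r^2)$, so that $y_{tt}-y_{rr}+U_y=0$. On $\{r>0\}$ the outward and inward energy densities $e_\pm=\frac14(y_t\mp y_r)^2+\frac12U$ satisfy
\[
\pm\p_te_\pm+\p_r(e_\pm-U)=-\tfrac12U_r ,
\]
where $U_r$ is taken at fixed $y$. For $r$ less than some $r_0$,
\[
-rU_r=\psi\sin2\psi+\frac{k^2+\psi kk'}{r^2}\ge\tfrac32U .
\]
Indeed, $\psi kk'\ge0$ always. For $|\psi|\le\frac12$ we have $\psi\sin2\psi\ge\frac32\sin^2\psi$. For $|\psi|\ge\frac12$ the term $k^2/(4r^2)$ dominates both trigonometric terms when $r$ is small.

Let $\de<r_0/2$, and let $\chi_\de=\chi(r/\de)\ge0$ with $\chi$ as in Section \ref{s:blow}. Let $\eta$ be Lipschitz with $\eta(0)=0$ and $0\le r\eta'\le\eta$. Then, in integrated form,
\begin{equation}\label{mor}
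\pm\frac d{dt}\int\eta\chi_\de e_\pm\,dr\ge\frac12\int\eta'\chi_\de e_\pm\,dr-\int\eta|\chi_\de'|e_\pm\,dr .
\end{equation}
There is no contribution from $r=0$. A cutoff at scale $\e$ produces an error $O(\iint_{\e<r<2\e}e_\pm)$, because $\eta\lec r$, and this tends to zero.

Put $m_\pm(t)=\int\chi_\de e_\pm\,dr$. By \eqref{loc} and the bounds on $Q$, we have $\limsup_{t\to\infty}\int_\de^{2\de}e_\pm\,dr\lec\de^3$. Taking $\eta=r$ in \eqref{mor} gives
\[
\limsup_{t\to\infty}\int_t^{t+1}m_\pm\lec\de .
\]
Taking $\eta=\min(r/\e,1)$ and letting $\e\to0$ gives
\[
m_\pm(t)\le m_\pm(t\pm s)+C\de^2\qquad(0\le s\le1)
\]
for large $t$. Averaging in $s$, we obtain $\limsup_{t\to\infty}m_\pm(t)\lec\de$.

Since $\de$ is arbitrary, \eqref{loc} now shows that $z_t,z_r\to0$ in $L^2(0,R)$ for every $R$. Hardy's inequality and the weak convergence of $z_t$ then give \eqref{goal}. This completes the proof of Theorem \ref{res}. \qed

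\end{document}
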